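\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\bbA}{\mathbb A}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbG}{\mathbb G}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\wh}{\widehat}

\begin{document}
\title[Functorial resolution of threefolds]
{Functorial resolution of threefolds in positive characteristic}
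\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a resolution of singularities for threefolds over a perfect
field of any positive characteristic which commutes with smooth morphisms
and with group actions, tame or wild. The non-canonical resolution of Cossart
and Piltant enters the proof only through its existence.
\end{abstract}

\maketitle

\section{Introduction}

In what follows $k_0$ is a perfect field of characteristic $p>0$ and $k$ is
an algebraic closure of $k_0$. A \emph{variety} is a reduced scheme of finite
type over $k_0$. A \emph{resolution} of a variety $X$ is a projective
birational morphism from a smooth variety to $X$ which is an isomorphism over
the smooth locus of $X$.

In characteristic zero, Hironaka's resolution \cite{Hi} can be chosen to
commute with smooth morphisms; see \cite{BM} and \cite{Ko}. This property
allows one to resolve group actions and stacks. In positive characteristic
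it is available for surfaces \cite{Li}, \cite{CJS}. Cossart and Piltant
\cite{CP1}, \cite{CP2} proved that threefolds can be resolved in every
characteristic. Their construction makes choices along each valuation and
patches the results, and it gives no control over automorphisms. Functorial or
equivariant resolutions have been obtained for special classes, such as tame
quotient singularities \cite{Bu} and certain varieties with a torus action
\cite{MN}. (The preprints \cite{Hu} and \cite{Ti} concern resolution in
arbitrary dimension; we neither use nor assess them.) Our main result covers
all threefolds, with no restriction on $p$.

\begin{thm}\label{main}
One can assign to every variety $X$ of dimension at most $3$ a resolution
$F(X)\to X$ in such a way that
\[ F(X')\simeq F(X)\times_X X' \]
over $X'$, for every smooth morphism $X'\to X$ of such varieties.
\end{thm}

\begin{cor}\label{cor}
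Let $X$ be a variety of dimension at most $3$ with an action of $G$, where
$G$ is an abstract group or a smooth algebraic group.
\begin{enumerate}
\item The action lifts to $F(X)$.
\item Every equivariant rational map from $X$ to a projective $G$-variety
becomes regular on a smooth $G$-variety which is projective and birational
over $X$.
\end{enumerate}
Moreover, every reduced Deligne--Mumford stack of finite type over $k_0$ and
of dimension at most $3$ has a representable resolution.
\end{cor}

For finite groups in characteristic zero, Abramovich and Wang \cite{AW}
deduced equivariant resolution from ordinary resolution by toroidal methods.
These do not apply to wild actions, and Theorem~\ref{main} requires invariance
under the whole automorphism group of a complete local ring.

Our proof rests on the observation that a point with an infinite orbit can be
made regular by resolution of surfaces. Thus a valuation with no invariant
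regular model must be fixed by the connected automorphism group of each of its
invariant neighborhoods. To rule this out, we start from a translation in a
non-invariant regular chart, of the largest size that fixes the valuation.
From its conjugates we build an approximate action of a vector group which is
normalized by the given automorphisms. A slight enlargement of this action
preserves an invariant neighborhood and moves the valuation.

\section{Invariant models}\label{s.models}

We shall use the following resolution theorems. All schemes are Noetherian.

\smallskip\noindent
(CP) \cite[Theorem~1.1]{CP2}. A reduced separated quasi-excellent scheme of
dimension at most $3$ admits a proper birational morphism from a regular
scheme which is an isomorphism over the regular locus.

\smallskip\noindent
(CJS) \cite[Theorem~0.1 and Corollary~0.4]{CJS}. A reduced excellent scheme
$S$ of dimension at most $2$ is made regular by a canonical sequence of
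blowups with regular centers contained in the singular loci, and every
automorphism of $S$ lifts to this sequence. A nowhere dense closed subset of a
regular excellent threefold becomes a simple normal crossing divisor after
blowups with regular centers lying over it.

\smallskip\noindent
(L) \cite{Li}. A normal excellent scheme of dimension $2$ becomes regular
after one blows up the singular points and normalizes finitely many times.

\smallskip
Let $(A,\fm)$ be a complete normal local $k$-algebra of dimension $3$ with
residue field $k$, and let $G$ be a group of ring automorphisms of $A$.
Fix a normal scheme $X_0$ which is the blowup of $\Spec A$ in a nonzero
$G$-invariant ideal; if $X_0$ is not specified, it is $\Spec A$.
A \emph{model} is the blowup of $X_0$ in a sheaf of ideals cosupported in the
closed fiber. It is a \emph{$G$-model} if this sheaf can be chosen
$G$-invariant. The class of $G$-models is closed under joins, normalization,
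and blowups of invariant ideals cosupported in the closed fiber. Every
$G$-model is also the blowup of a $G$-invariant ideal of $A$.

Let $\Xi$ be a finite $G$-stable set of non-closed points in the closed fiber
of a $G$-model $X$. These points have codimension at most $2$. Normalize $X$,
and then repeatedly blow up the closure of the set of singular points over
$\Xi$ and normalize. By (L) we obtain
\begin{equation}\label{e.lip}
\begin{gathered}
\text{a $G$-model $X'\to X$ which is regular over $\Xi$}\\
\text{and is an isomorphism over the regular locus of $X$.}
\end{gathered}
\end{equation}

By a \emph{valuation} we mean a valuation ring $V$ of the fraction field of $A$
which dominates $A$. The local ring of a model at the center of $V$ is called a
\emph{local model}, and the union of all local models is denoted by $O_V$. We
call $V$ \emph{$G$-regular} if its center on some $G$-model is a regular point,
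and \emph{$G$-singular} otherwise.

In part (2) of the next lemma we pass from a subgroup of finite index to $G$
by means of the finitely many translates of an ideal, as in \cite[\S5]{RY}.

\begin{lem}\label{l.orbit}
\textup{(1)} If $V$ is $G$-singular, then its center on every $G$-model is a
closed point with a finite orbit.

\textup{(2)} Suppose that the center of $V$ on every $G$-model has a finite
orbit. Let $\cI$ be a sheaf of ideals on $X_0$ cosupported in the closed
fiber. Then there is a $G$-model, on which $V$ has center $\xi$, such that
$\cI\cO_\xi$ is principal and invariant under the stabilizer of $\xi$. In
particular, $O_V$ is the union of local rings of $G$-models.
\end{lem}

\begin{proof}
(1) Otherwise every component of the closure of the orbit has positive
dimension. Apply \eqref{e.lip} to the generic points of these components. The
image in $X$ of the singular locus of $X'$ is closed and $G$-stable, and it
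does not contain the closure of the orbit. Hence it misses the orbit, and $V$
is $G$-regular.

(2) Put $G_0=G$. Inductively, let $\cJ_i=\sum_{\gamma\in G_i}\gamma\cI$, let
$X_{i+1}$ be the blowup of $X_i$ in the product of the finitely many
$G$-translates of $\cJ_i$, and let $G_{i+1}\subset G_i$ be the stabilizer of
the center of $V$ on $X_{i+1}$. Choose $n$ such that $\cI(n)$ is globally
generated. Then so is every $\cJ_i(n)$, and $H^0(\cI(n))$ has finite colength
in $H^0(\cO_{X_0}(n))$. Therefore $\cJ_i=\cJ_{i+1}$ for some $i$. At the center
$\xi\in X_{i+1}$ this ideal is principal and $G_{i+1}$-invariant. Being
principal, it equals $(\gamma\cI)\cO_\xi$ for some $\gamma\in G_{i+1}$, and so
it equals $\cI\cO_\xi$.
\end{proof}

The images of the algebraic groups $\Aut_k(A/\fm^{n'})$ in $\Aut_k(A/\fm^n)$
stabilize as $n'\to\infty$. So $\Aut_k(A)$ is the limit of a surjective system
of closed subgroups $\mathbf G_n\subset\Aut_k(A/\fm^n)$. We write
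$\Aut^\circ(A)$ for the limit of their identity components $\mathbf
G_n^\circ$. It contains every action of $\bbG_m$, and every family of
$k$-automorphisms $\varphi_v$, $v\in k^m$, with $\varphi_0=\id$, which is
polynomial in $v$ modulo each power of $\fm$.

\begin{lem}\label{l.fix}
If $G\supset\Aut_k(A)$ and $V$ is $G$-singular, then $\Aut^\circ(A)$ preserves
$O_V$.
\end{lem}

\begin{proof}
By the Artin--Rees lemma, $\Aut^\circ(A)$ acts on the closed fiber of a
$G$-model algebraically through some $\mathbf G_n^\circ$. By
Lemma~\ref{l.orbit}(1) it fixes the center. Now apply Lemma~\ref{l.orbit}(2).
\end{proof}

\section{Equivariant principalization and patching}

The two results of this section are known without the group action; see
\cite[\S4]{CP1}. The proof of the second one is Zariski's patching argument
\cite{Za}.

\begin{prop}\label{p.princ}
Let $Y$ be a regular open subscheme of a scheme proper and birational over
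$\Spec A$, and suppose that the action of $G$ lifts to $Y$. Let $I\subset A$ be
a nonzero $G$-invariant ideal which is locally principal on $Y$ outside the
closed fiber. Then $I$ becomes locally principal after a sequence of blowups
with regular $G$-invariant centers, each contained in the locus where $I$ is not
yet principal.
\end{prop}

\begin{proof}
Let $f_1,\dots,f_n$ be a minimal system of generators of $I^2$, and let $A'$ be
the localization of $A[z_1,\dots,z_n]$ at the prime generated by $\fm$. Each
$\gamma\in G$ transforms the $f_i$ by a matrix in $\operatorname{GL}_n(A)$,
and so lifts to an automorphism of $A'$ fixing $h=\sum z_if_i$.

We construct $Y=Y_0\leftarrow Y_1\leftarrow\cdots$. Put $Y_j'=Y_j\times_AA'$,
and call a point in the closed fiber of $Y'_j$ \emph{constant} if it is the
generic point of a fiber of $Y_j'\to Y_j$. Dividing $I^2\cO_{Y_j}$ and $h$ by
the divisorial part of $I^2\cO_{Y_j}$, we get an ideal $\cJ_j$ on $Y_j$ and a
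hypersurface $S(Y_j)\subset Y_j'$. The zero set $Z_j$ of $\cJ_j$ is of finite
type over $k$ and has dimension at most $1$. Since $h$ is linear in $z$, the
hypersurface is regular outside $Z_j\otimes k(z)$, and in particular it is
reduced. Let $S_0\leftarrow S_1\leftarrow\cdots$ be the sequence given by
(CJS) for $S_0=S(Y_0)$, with centers $D_j$.

Assume that we have $Y_j$ and an open set $U_j\subset Y_j'$, stable under the
lifted automorphisms and containing all constant points, such that
$S(Y_j)\cap U_j$ is identified over $S_0$ with an open subscheme of $S_j$.
Since $\dim Z_j\le1$, each component of $D_j\cap U_j$ either has a constant
generic point or is a non-constant closed point. Remove the components of the
second kind from $U_j$. Then $D_j\cap U_j$ is the preimage of a reduced closed
subscheme $C_j\subset Z_j$. This subscheme is regular by faithful flatness at
the constant points, and it is $G$-invariant by (CJS). Let $Y_{j+1}$ be the
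blowup of $C_j$ and $U_{j+1}$ the preimage of $U_j$. As $S(Y_{j+1})$ is the
strict transform of $S(Y_j)$, the induction continues.

At the end $S(Y_j)$ is regular at all of its constant points, so $\cJ_j$ has
order at most $1$ everywhere. But $\cJ_j$ is the square of an ideal, and hence
it is the unit ideal.
\end{proof}

Given $G$-models $X$ and $Y$, apply Proposition~\ref{p.princ} to the regular
locus of $X$ and an invariant ideal of $A$ whose blowup is $Y$. Extend the
blowups to $X$ by taking closures of the centers, and form the join with $Y$.
We denote the resulting $G$-model by $X*Y$. It dominates $X$ and $Y$, and it is
regular over the regular locus of $X$.

\begin{prop}\label{p.patch}
If every valuation is $G$-regular, then there is a regular $G$-model.
\end{prop}

\begin{proof}
The space of valuations is quasi-compact. It therefore suffices, given
$G$-models $X_1$ and $X_2$, to find a $G$-model on which a valuation has a
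regular center whenever it has one on $X_1$ or on $X_2$.

Let $U$ be the regular locus of $X_1$. Replacing $X_2$ by $X_2*X_1$ and using
\eqref{e.lip}, we may assume that $X_2$ dominates $X_1$ and is regular over
the non-closed points of $U$. Over the local ring of such a point,
$X_2\to X_1$ is a composition of point blowups, by the factorization theorem
in dimension $2$. Put $X_1'=X_1*X_2$. Its construction blows up only points
at which the map to $X_2$ is undefined. Hence $X_1'\to X_2$ is an isomorphism
over $U\setminus\Phi$, for a finite set $\Phi\subset U$ of closed points.

Put $X_2'=X_2*X_1'$. Then $X_2'\to X_1'$ is also an isomorphism over
$U\setminus\Phi$. Apply Proposition~\ref{p.princ} to the preimage of $U$ in
$X_1'$ and an invariant ideal defining $X_2'$. All centers lie over $\Phi$,
so we get a $G$-model $X_1''$ which agrees with $X_1'$ away from $\Phi$, and
which over $U$ is regular and dominates $X_2'$. The join of $X_1''$ and $X_2'$
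equals $X_1''$ over $U$ and $X_2'$ over $X_1\setminus\Phi$. It has the
required property.
\end{proof}

\section{Reduction to valuations of rational rank one}\label{s.red}

Let $X$ be a normal variety of pure dimension $3$, and let $(R,\fm)$ be the
completed local ring of $X_k$ at a closed point. Let $K$ be the fraction field
of $R$ and $\Gamma=\Aut_{k_0}(R)$. We use the terminology of
Section~\ref{s.models} for $A=R$ and $G=\Gamma$, and we assume that $X_0$ is
regular outside the closed fiber.

\begin{prop}\label{p.lu}
Every valuation is $\Gamma$-regular.
\end{prop}

The proof will be completed in Section~\ref{s.lu}. \emph{Until then $V$
denotes a $\Gamma$-singular valuation.}

Write $\Gamma^\circ=\Aut^\circ(R)$, and let $\Gamma_N$ be the kernel of
$\Aut_k(R)\to\mathbf G_N$. For every sufficiently large finite extension
$k'/k_0$, the group $\Gal(k/k')$ is a subgroup of $\Gamma$. The subgroups
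$\Gamma^\circ\Gamma_N\Gal(k/k')$ have finite index in $\Gamma$. Their cosets
define a compact topology on $\Gamma/\Gamma^\circ$, since
$\Aut_k(R)/\Gamma^\circ$ and $\Gal(k/k')$ are profinite. A sheaf of ideals
cosupported in the closed fiber of $X_0$, or a point of the closed fiber of a
$\Gamma$-model, is fixed by $\Gamma_N\Gal(k/k')$ for large $N$ and $k'$. So its
stabilizer is open as soon as it contains $\Gamma^\circ$.

Let $H\subset\Gamma$ be the stabilizer of $O_V$. By Lemmas~\ref{l.orbit}
and~\ref{l.fix}, it is the intersection of the stabilizers of the centers of
$V$ on all $\Gamma$-models, and it contains $\Gamma^\circ$. Every local model is
dominated by a normal $H$-invariant one. Fix $x\in\fm$ with $\fm O_V=xO_V$;
from now on we consider only local models $O$ with $\fm O=xO$. The ideal
$\fp=\sqrt{xO_V}=O_V\cap\sqrt{xV}$ is prime and $H$-invariant.

The following lemma is an invariant form of the reduction to rank one
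in~\cite{NS}.

\begin{lem}\label{l.rank}
$\fp$ is the maximal ideal of $O_V$.
\end{lem}

\begin{proof}
If not, $\fp$ defines a non-closed point $\xi$ in the closed fiber of a
$\Gamma$-model $Y$. Its orbit is finite because $\Gamma^\circ\subset H$. By
\eqref{e.lip} we may assume that $Y$ is regular at $\xi$. Let $Z$ be the reduced
closure of the orbit, and $P$ its ideal. Blowing up in $Y$ the centers that
(CJS) provides for $Z$, we may assume that $Z$ is regular.

Put $\cN=P/P^2$. As $\dim Z\le2$, the sheaf $\cN^{**}$ is locally free of rank
$e=3-\dim Z$. The kernel and cokernel of $\cN\to\cN^{**}$ have nowhere dense
invariant support. If $\dim Z=2$, blow up the isolated points of this support.
We can then find an invariant effective Cartier divisor $D$ on $Z$ whose ideal
annihilates both sheaves. Let $Q\subset P$ be the preimage of $\cN^{**}(-D)$
and let $P_D$ be the ideal of $D$ in $Y$. We claim that the blowup of the
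invariant ideal $Q+P_D^3$ is regular at the center of $V$.

In the local model $O$ given by $Y$, write $P_D=(g)+P$. Then $gP+P^2\subset Q$,
so $Q+P_D^3=Q+(g^3)$. Since $Q\subset\fp$ and $g\notin\fp$, the new local
model $O'$ is a localization of $O[Q/g^3]$, and $\fq=(Q/g^3)O'$ is a proper
ideal containing $P$. Let $q_1,\dots,q_e\in Q$ map to a basis of $g\cN^{**}$.
Modulo these elements, $Q$ is generated by elements $q$ with $gq\in P^2$. For
such $q$ we have $g^3q\in Q^2$, and so $q/g^3\in\fq^2$. By Nakayama's lemma
$\fq$ is generated by $e$ elements. Since $O'/\fq$ is a quotient of $O/P$, the
maximal ideal of $O'$ is generated by three elements. Thus $O'$ is regular,
contrary to the choice of $V$.
\end{proof}

The rank one valuation ring $V_{\sqrt{xV}}/\bigcap_nx^nV$ now gives a
multiplicative seminorm $\nu=|\cdot|$ on $O_V$, trivial on $k$, which is less
than $1$ exactly on the maximal ideal. It is $H$-invariant, its residue field is
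$k$, and it extends by continuity to the completion of every local model. It
determines the centers of $V$, and they determine it up to a power. We shall
therefore not distinguish $\nu$ from any valuation having these centers.

\begin{lem}\label{l.her}
Let $O$ be a normal $H$-invariant local model. Then $\nu$ is $H$-singular for
the ring $\wh O$. In particular, $O$ is not regular and $\Aut^\circ(\wh O)$
fixes $\nu$.
\end{lem}

\begin{proof}
Let $O$ be a local ring of the blowup of $\cI$. The principal ideal $\cI O$
has finitely many $H$-translates, since $H$ permutes the components of
$\{x=0\}$. Replacing $\cI$ by a finite product of translates, we may assume that
$\cI O$ is $H$-invariant. Then the blowup of $\sum_{\gamma\in H}\gamma\cI$
still has the local ring $O$. So $O$ comes from an $H$-model. If $\nu$ were
$H$-regular for $\wh O$, we would get an $H$-model $Y$ of $X_0$ regular at the
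center of $V$.

The stabilizer in $\Gamma$ of an $H$-invariant ideal defining $Y$ is open. By
compactness it contains the stabilizer $\Gamma_\xi$ of the center $\xi$ on some
$\Gamma$-model $X_1$. By Lemma~\ref{l.rank} there is a $\Gamma$-model
$X_2\to X_1$ at whose center a power of $\fm_\xi$ lies in $(x)$. The
$\Gamma_\xi$-model $Y*X_2$ is regular at the center, and it is the blowup of
$X_1$ in a $\Gamma_\xi$-invariant ideal $\cJ$ cosupported in the closed fiber.
For large $n$, the blowup of $\cJ+\fm_\xi^n$ has the same local ring at the
center. The distinct $\Gamma$-translates of this last ideal are cosupported at
distinct points. Blowing up their product shows that $V$ is $\Gamma$-regular, a
contradiction. The last assertion is Lemma~\ref{l.fix} for the group of all
automorphisms of $\wh O$.
\end{proof}

Let $s$ be the rational rank of the value group of $\nu$. A \emph{chart} is a
regular local model $T$, with regular parameters $t=(t_1,t_2,t_3)$, such that
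$\sqrt{xT}=(t_1\cdots t_s)$ and $|t_1|,\dots,|t_s|$ are multiplicatively
independent. Let $\partial^\alpha$ be the Hasse derivatives of
$\wh T=k[[t]]$, and put
\[ \lambda(T)=\sup\{\lambda\ge0:\ |\partial^\alpha f|\,\lambda^{|\alpha|}\le|f|
\text{ for all } f\in\wh T \text{ and all } \alpha\}. \]

\begin{lem}\label{l.chart}
\textup{(1)} Given finitely many elements $f$ of a local model $O$ with
$|f|\ne0$, there is a chart dominating $O$ in which each of them is a unit
times a monomial in $t_1,\dots,t_s$.

\textup{(2)} For every chart, $\lambda(T)>0$. Consequently $\nu$ is an absolute
value on $K$.
\end{lem}

\begin{proof}
(1) Let $Y\to X_0$ be given by (CP). By \cite[I.5.7.12]{RG} it is dominated by
a model $Y_1$. We may assume that the local model of $Y_1$ dominates $O$ and
that each $f$ divides a power of $x$ there. Proposition~\ref{p.princ}, for the
trivial group, gives a regular blowup of $Y$ which dominates $Y_1$. It is the
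blowup of $Y_1$ in the same ideal, so it is a model. By (CJS) we may assume that
its reduced closed fiber has simple normal crossings.

Suppose that the equations of the components through the center have
dependent absolute values. Then two distinct monomials in them have the same
absolute value. Blow up strata until their ratio is a unit; this lowers the
number of components through the center. Repeating this, we make the values
independent. There are $s$ of them, provided that we have included among the
$f$ some elements with $s$ independent values.

(2) Let $O$ be a normal $H$-invariant local model dominating $T$. It is a
localization of $T[f_1/g,\dots,f_r/g]$, where $g$ divides $x^n$ in $O$. For
$v\in k^3$, the substitution $t\mapsto t+vx^{n+2}$ extends to a homomorphism
$O\to\wh O$ congruent to the identity modulo $x^2$, and hence to an element of
$\Aut^\circ(\wh O)$. By Lemma~\ref{l.her}, $|f(t+vx^{n+2})|=|f|$ for all $v$ and
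all $f\in\wh T$. Since $k$ is infinite, $\lambda(T)\ge|x|^{n+2}$. Finally, if
$|f|=0$ then $|\partial^\alpha f|=0$ for all $\alpha$, so no $\partial^\alpha f$
is a unit, and $f=0$.
\end{proof}

\begin{prop}\label{p.rr}
The rational rank $s$ is equal to $1$.
\end{prop}

\begin{proof}
Suppose that $s=2$ or $3$. Applying Lemma~\ref{l.orbit}(2) to ideals of the
form $(f)+\fm^n$, we note the following. If $H$ fixes an absolute value $w$ on
$K$ centered at $\fm$, and $f\in K^*$, then all $\gamma f/f$, $\gamma\in H$,
are units at the center of $w$ on some $H$-model.

Take a chart $T$, and an $H$-invariant local model $O$ dominating it in which
all $\gamma t_i/t_i$ are units and $\fm_T^n\subset xO$ for some $n$. Take a chart
$T'$ dominating $O$. Let $w$ be the monomial absolute value centered at
$\fp'=(t_1',\dots,t_s')$ with $|t'_i|_w=|t'_i|$ for $i\le s$. Then $w\ge\nu$ on
$T'$.

We claim that $H$ fixes $w$. If $s=3$ then $w=\nu$. Let $s=2$ and
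$\gamma\in H$. Both $w$ and $w\circ\gamma$ are at least $\nu$ on $O$, agree with
$\nu$ on $t_1$ and $t_2$, and are less than $1$ on $\fm_T$. So they agree with
$\nu$ on the field $k(t_1,t_2)$ and are at least $\nu$ on $k(t_1,t_2)[t_3]$. The
points of the Berkovich affine line which dominate a given point are totally
ordered \cite[\S4.2]{Be}. Thus $w$ and $w\circ\gamma$ are comparable on $k[t]$,
by continuity on $T$, and hence on $R$. For $\epsilon>0$ the ideals
$\{|f|_w\le\epsilon\}$ and $\{|\gamma f|_w\le\epsilon\}$ of $R$ have the same
finite colength, and one contains the other. They are therefore equal, which
proves the claim.

By Lemma~\ref{l.orbit}(2), the local ring $O_w$ of some $H$-model at the center
of $w$ dominates $T'_{\fp'}$, and all $\gamma t'_i/t'_i$ are units in it.
Monomial blowups in $t_1',\dots,t_s'$ give charts $T''$, and the corresponding
rings $T''_{\fp''}$ exhaust the valuation ring of $w$. Choose one which
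dominates $O_w$. It is a localization of a ring generated over $O_w$ by Laurent
monomials in the $t_i'$, so it is $H$-invariant. If $s=3$, this contradicts
Lemma~\ref{l.her}.

Let $s=2$. The ring $S=O[1/x]\cap T''_{\fp''}$ is $H$-invariant, and it lies in
$T''$ because all prime factors of $x$ in $T''$ belong to $\fp''$. Write $T''$
as a localization of $O[f_1/g,\dots,f_r/g]$, where $g$ divides a power of $x$ in
$T''$. For suitable $e>0$ and $a,b\in\bbZ$, the element $u=g^et_1^at_2^b$ is a
unit of $T''$. Both $u$ and the $uf_i/g$ lie in $S$. So $T''$ is the
localization of $S$ at the center of $\nu$, and it is $H$-invariant. This again
contradicts Lemma~\ref{l.her}.
\end{proof}

\section{Approximate actions of vector groups}

We keep the notation of Section~\ref{s.red}, and now $s=1$. The first lemma
says that in a suitable chart, translations of size almost $1$ fix $\nu$.

\begin{lem}\label{l.hensel}
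For every $\theta<1$, each local model is dominated by a chart $T$ with
$\lambda(T)>\theta$. In particular, the value group of $\nu$ is not discrete.
\end{lem}

\begin{proof}
Fix a chart $T_0$ with parameters $t^0$. For a chart $T$ dominating it, put
$J(T)=|\det(\partial t^0/\partial t)|$. If $t_j=f/g$ with $f,g\in T_0$, the
entries $(\partial_if-t_j\partial_ig)/g$ of the inverse matrix have absolute
value at most $\lambda(T_0)^{-1}$. So $J(T)\ge\lambda(T_0)^3$. Given $\delta<1$,
we can therefore choose $T$ such that $J(T')\ge\delta J(T)$ for all charts $T'$
dominating $T$.

Let $0\neq f\in T$, and choose $T'$ in which $f,t_1,t_2,t_3$ are units times
powers of $t_1'$. Then $t_1'$ divides $\det(\partial t/\partial t')$, so
$|t_1'|\ge|\det(\partial t/\partial t')|\ge\delta$. Let $c$ be a vector over a
complete extension of $K$ with $|c|<\delta^2$. By Hensel's lemma there is $c'$
with $|c'|<\delta$ and $t(t'+c')=t+c$. Then $|t_1'+c_1'|=|t_1'|$, and hence
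$|f(t+c)|=|f|$. This gives $\lambda(T)\ge\delta^2$. The last assertion follows
from $\lambda(T)\le|t_1|<1$.
\end{proof}

\begin{lem}\label{l.torus}
Suppose that $\bbG_m$ acts on $R$, or on the completion of a local model, and
fixes $\nu$. Then $|f|=0$ for every eigenvector $f$ of nonzero weight.
Moreover, the groups $\mathbf G_N^\circ$ of $R$ are unipotent.
\end{lem}

\begin{proof}
By invariance, $|f|$ is the maximum of the values of the homogeneous
components of $f$. If $f$ and $g$ are eigenvectors with $|f|=|g|\ne0$, then
$|f-ag|<|f|$ for some $a\in k$, so their weights are equal. The weight is thus a
homomorphism from the value group to $\bbZ$. It is zero, because this group
has rational rank $1$ and is not discrete.

The kernels of the maps $\mathbf G_{n+1}\to\mathbf G_n$, $n\ge2$, are unipotent
group schemes. So a nontrivial torus in $\mathbf G_N^\circ$ would give a
nontrivial action of $\bbG_m$ on $R$ through $\Gamma^\circ\subset H$. This is
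impossible, as $\nu$ is an absolute value on $R$.
\end{proof}

For a local model $O$, let $D(O)$ be the generic fiber of the formal spectrum of
$\wh O$ over $k((x))$, as a Berkovich space. These spaces form a basis of open
neighborhoods of the point $\nu$ in any one of them. For a chart, $D(T)$ is the
domain in $\bbA^3$ where $|t_1|$ has a fixed value and $|t_2|,|t_3|<1$. We regard
all of them as analytic spaces over the trivially valued field $k$, so that
morphisms need not fix $x$. If $O$ is $H$-invariant, then $H$ acts semilinearly
on $D(O)$ and on the affinoid domains $D(O,\rho)=\{|\fm_O|\le\rho\}$, $\rho<1$.

Let $\cK$ be the completion of $K$. Let $B_r$ be a closed polydisc with
coordinates $c=(c_1,\dots,c_m)$ and arbitrary positive real radii, and let
$\cK\langle c\rangle$ be its algebra over $\cK$, with the Gauss norm
$\|\cdot\|$. A \emph{family} is a germ along $\{\nu\}\times B_r$ of a morphism
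$(b,c)\mapsto\sigma(c)b$ from $D(O)\times\bbA^m$ to $D(O)$, such that
$\sigma(0)=\id$ and
\[ \|\Delta_\sigma f\|<|f|\quad\text{for all } f\in K^*,\qquad
\text{where }\ \Delta_\sigma f=\sigma^*f-f\in\cK\langle c\rangle. \]
Then $\sigma^*$ extends to an isometric endomorphism of $\cK\langle c\rangle$
fixing $c$, and $\|\sigma^*F-F\|<\|F\|$ for all $F\ne0$. We can compose families
(adding dummy parameters if necessary) and conjugate them by $H$. We can also
substitute for $c$ a polynomial map of polydiscs which is defined over $k$ and
sends $0$ to $0$.

Put $d(\sigma,\sigma')=\sup_{f\in K^*}\|\sigma^*f-\sigma'^*f\|/|f|$. This
function satisfies the ultrametric inequality and is invariant under conjugation,
and $d(\sigma\omega,\sigma'\omega')\le\max(d(\sigma,\sigma'),d(\omega,\omega'))$.
We write $\sigma\equiv\sigma'$ if $d(\sigma,\sigma')<1$, and we call $\sigma$
\emph{small} if $\sigma\equiv\id$. The same formula defines $d$ for elements of
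$H$. By Taylor's formula, if $\sigma$ is a family and $\sigma'$ is any germ with
$\sigma'(0)=\id$, then
\begin{equation}\label{e.taylor}
\|\sigma^*t-\sigma'^*t\|\le\theta<\lambda(T)\quad\Longrightarrow\quad
\text{$\sigma'$ is a family and } d(\sigma,\sigma')\le\theta/\lambda(T).
\end{equation}
We call a family \emph{bounded} if, for some $\theta<1$, its $H$-conjugates fall
into finitely many classes under the relation $d\le\theta$. This property is
preserved by $\equiv$, composition, conjugation and substitution.

\begin{prop}\label{p.start}
There exists a bounded family which is not small.
\end{prop}

\begin{proof}
Fix a chart $T$, an $H$-invariant local model $O$ dominating it, and
$0<\theta<1$. Choose $M$ with $|\fm_O|^M\le\theta\lambda(T)$, and $N$ such that
$\Gamma_N$ acts trivially on $O/\fm_O^M$. By Taylor's formula
$\Gamma_N\subset H$, and $d(\gamma,\id)\le\theta$ for $\gamma\in\Gamma_N$.

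Let $\sigma$ be a family of the form $t\mapsto t+P(c)$ with $P\in K[c]^3$. For
large $k'$, the elements $\gamma\in H\cap\Gal(k/k')$ move $t$ and the
coefficients of $P$ so little that $d(\gamma\sigma\gamma^{-1},\sigma)\le\theta$.
The subgroup $\Gamma^\circ\Gamma_N(H\cap\Gal(k/k'))$ has finite index in $H$.
So $\sigma$ is bounded as soon as
\begin{equation}\label{e.cent}
\sup\nolimits_{\gamma\in\Gamma^\circ}d(\gamma\sigma\gamma^{-1},\sigma)<1.
\end{equation}

Suppose first that $\sup_{\gamma\in\Gamma^\circ}d(\gamma,\id)<1$; then
\eqref{e.cent} is automatic. Let $\sigma$ be the translation
$t\mapsto(t_1,t_2+c,t_3)$, and let $r$ be the largest radius for which
$\|\sigma^*f\|=|f|$ for all $f\in\wh T$. We have $\lambda(T)\le r\le|t_2|$. For
$0\ne f\in T$ there are $e>0$, $b\ge0$ and $a\in k$ with $|f^e-at_1^b|<|f|^e$.
Since $\sigma$ fixes $t_1$, it follows that $\|(\sigma^*f/f)^e-1\|<1$. The series
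$\sigma^*f/f$ has constant term $1$, so $\|\sigma^*f/f-1\|<1$. Thus $\sigma$ is
a family. If it were small, Lemma~\ref{l.hensel} would give a chart $T'$
dominating $T$ with $\|\sigma^*t'-t'\|<\lambda(T')$. This inequality persists on
a slightly larger disc, and by Taylor's formula $\sigma^*$ would preserve norms
there. This contradicts the choice of $r$.

Suppose now that $\sup_{\gamma\in\Gamma^\circ}d(\gamma,\id)=1$. By
Lemma~\ref{l.torus}, each $\gamma\in\Gamma^\circ$ has $p$-power order modulo
$\Gamma_N$. So the residue of $\gamma f/f$ is $1$, that is, $|\gamma f-f|<|f|$
for $f\in K^*$. Let $Z$ be the last term of the lower central series of
$\mathbf G_N^\circ$ such that $\sup d(\gamma,\id)=1$ on the preimage of $Z$ in
$\Gamma^\circ$. Identify the variety $Z$ with $\bbA^m$, the identity being the
origin, and choose lifts $\gamma_v\in\Gamma^\circ$ of the points $v\in k^m$.
There is $P\in O[c]^3$ with $P(0)=0$ and $\gamma_vt\equiv t+P(v)$ modulo
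$\fm_O^M$. Define $\sigma$ by $t\mapsto t+P(c)$ on the polydisc of radius $1$.
Then $d(\sigma(v),\gamma_v)\le\theta$ for all $v\in k^m$. On this polydisc the
Gauss norm of a series is attained at a point of $k^m$. Hence $\sigma$ is a
family, and it is not small. It satisfies \eqref{e.cent}, because the
commutators $[\gamma,\gamma_v]$ lie over the next term of the lower central
series.
\end{proof}

To improve this family we need a dimension count.

\begin{lem}\label{l.four}
There are no families $\sigma_1,\dots,\sigma_4$ with the following property:
for every $i$ and every $\theta<1$, some $f\in K^*$ satisfies
\[ \|\Delta_{\sigma_i}f\|>\theta\,\|\Delta_{\sigma_j}f\|\ \text{ for } j<i,
\qquad \|\Delta_{\sigma_i}f\|>\|\Delta_{\sigma_j}f\|\ \text{ for } j>i. \]
\end{lem}

\begin{proof}
Give the families disjoint sets of parameters $c^1,\dots,c^4$, and embed
$\cK\langle c^1,\dots,c^4\rangle$ isometrically in a complete algebraically
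closed field $\Omega$. The product $\sigma_1(z_1c^1)\cdots\sigma_4(z_4c^4)$,
with scalars $|z_j|\le1$, gives a continuous homomorphism $\psi$ from $\cK$ to
the Tate algebra $\Omega\langle z_1,\dots,z_4\rangle$. The three equations
$\psi(t)=t$ hold at $z=0$. So their zero set has an irreducible component $Y$ of
positive dimension through $0$. By continuity, $\psi(f)=f$ on $Y$ for all
$f\in K$.

The reduction of $Y$ has pure dimension $\dim Y$ and is finite over $\bbA^4$;
see \cite[\S6.3]{BGR}. Choose a component through the reduction of $0$, and let
$y\in Y$ be the corresponding Shilov point \cite[2.4.4]{Be}. For each $j$, either
$|z_j(y)|<1$ or the residue of $z_j(y)$ is transcendental over the residue field
of $\Omega$. The second case occurs; let $i$ be the first index for which it
does. Choose $\theta<1$ with $|z_j(y)|\le\theta$ for $j<i$, and take $f$ as in
the statement.

By telescoping, $\psi(f)-f$ is a sum of four series. The $j$th is obtained from
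$(\Delta_{\sigma_j}f)(z_jc^j)$ by changing each coefficient $g$ by an amount of
norm less than $|g|$. At $y$ it has absolute value at most
$|z_j(y)|\,\|\Delta_{\sigma_j}f\|$, and for $j=i$ exactly
$\|\Delta_{\sigma_i}f\|$. So the $i$th series dominates the others, and
$\psi(f)\ne f$ at $y$. This is a contradiction.
\end{proof}

\begin{prop}\label{p.add}
There are $\theta<1$ and a family $\Sigma(c)$, on a polydisc with all radii
equal, such that
\begin{enumerate}
\item $\Sigma$ is not small;
\item $d(\Sigma(c)\Sigma(c'),\Sigma(c+c'))\le\theta$;
\item for every $\gamma\in H$ there is a permutation $\pi_\gamma$ of the
parameters such that $d(\gamma^{-1}\Sigma(c)\gamma,\Sigma(\pi_\gamma c))\le\theta$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: a minimal family.}
Write $\omega\preceq\sigma$ if there is $\theta<1$ such that
\[ \|\Delta_\omega f\|\le\max(\|\Delta_\sigma f\|,\theta|f|)
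\quad\text{for all } f\in K^*, \]
and $\omega\prec\sigma$ if this holds with strict inequality. These relations are
transitive and depend only on the classes modulo $\equiv$. Call $\sigma$
\emph{symmetric} if $\gamma\sigma\gamma^{-1}\preceq\sigma$ for all $\gamma\in H$.
For a bounded family $\omega$, let $\omega^\sharp$ be the product, in disjoint
sets of parameters, of representatives $\omega_i$ of the finitely many classes of
its conjugates. Then $\|\Delta_{\omega^\sharp}f\|=\max_i\|\Delta_{\omega_i}f\|$.
So $\omega^\sharp$ is bounded and symmetric, and it is small only if $\omega$ is.
If $\omega\prec\sigma$ and $\sigma$ is symmetric, then $\omega^\sharp\prec\sigma$.

There is no chain $\sigma_4\prec\sigma_3\prec\sigma_2\prec\sigma_1$ of families
that are not small: elements $f$ with $\|\Delta_{\sigma_i}f\|/|f|$ close to $1$
would contradict Lemma~\ref{l.four}. By Proposition~\ref{p.start} we can
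therefore fix a bounded symmetric family $\sigma(c_1,\dots,c_m)$ which is not
small, but such that every bounded $\omega\prec\sigma$ is small.

If $\|\Delta_\omega f\|\le\|\Delta_\sigma f\|\ne0$, let $L_f(\omega)$ be the
class of $\Delta_\omega f$ modulo series of norm less than $\|\Delta_\sigma f\|$.
It is a finite sum of monomials, and
$L_f(\omega\omega')=L_f(\omega)+L_f(\omega')$. We claim that for bounded
$\omega,\omega'\preceq\sigma$,
\begin{equation}\label{e.lead}
L_f(\omega)=L_f(\omega')\text{ whenever $\|\Delta_\sigma f\|/|f|$ is close to $1$}
\quad\Longrightarrow\quad\omega\equiv\omega'.
\end{equation}
Indeed, as the characteristic is $p$, we have
$\omega\omega'^{\,p-1}\prec\sigma$ and $\omega'^{\,p}\prec\sigma$. Both families
are therefore small, and $\omega\equiv\omega\omega'^{\,p}\equiv\omega'$.

\emph{Step 2: separation of monomials.}
Every exponent $\beta\ne0$ is uniquely of the form $p^j\alpha$ with
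$\alpha\notin p\bbZ^m$; we call $\alpha$ its \emph{type}. Let $E$ be a finite set
of types and $\alpha\in E$. For large $e$ and $q=p^e$, the vectors $p^j\beta$,
with $\beta\in E$ and $0\le j<e$, are distinct modulo $q-1$. For
$\zeta\in(\bbF_q^*)^m$, let $n_\zeta\ge0$ be an integer representing
$(-1)^m\operatorname{Tr}_{\bbF_q/\bbF_p}(\zeta^{-\alpha})$. By orthogonality of
characters, $\sum_\zeta n_\zeta\zeta^\beta$ is $1$ if $\beta$ has type $\alpha$,
and $0$ if its type is in $E\setminus\{\alpha\}$. Put
\[ \sigma_\alpha(c)=\prod\nolimits_\zeta\sigma(\zeta c)^{n_\zeta}, \]
the factors being taken in any order. This family is bounded. If all types
occurring in $L_f(\sigma)$ lie in $E$, then $L_f(\sigma_\alpha)$ is the part of
$L_f(\sigma)$ of type $\alpha$.

Only finitely many types occur in all the $L_f(\sigma)$ together. Otherwise we
could find $f_1,\dots,f_4$ and types $\alpha_1,\dots,\alpha_4$ such that
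$\alpha_j$ occurs in $L_{f_j}(\sigma)$ but not in $L_{f_i}(\sigma)$ for $i<j$.
Taking for $E$ the types that occur in these four forms, we would get families
$\sigma_{\alpha_1},\dots,\sigma_{\alpha_4}$ contradicting Lemma~\ref{l.four}.

Now let $E$ be the set of all types that occur. By \eqref{e.lead},
$\sigma\equiv\prod_{\alpha\in E}\sigma_\alpha$. Hence some $\sigma_\alpha$ is not
small; fix this $\alpha=(a_1,\dots,a_m)$.

\emph{Step 3: an additive family.}
Each $L_f(\sigma_\alpha)$ is an additive polynomial in $c^\alpha$. Let $w$ be a
new parameter of radius $1$. For $i\ne j$, the substitutions
$c_i\mapsto w^{a_j}c_i$ and $c_j\mapsto w^{a_i}c_j$ have the same effect on
$c^\alpha$. By \eqref{e.lead} they transform $\sigma_\alpha$ into families which
agree modulo $\equiv$. Write $\alpha=h\alpha'$ with $\alpha'$ primitive; then
$p\nmid h$. Choose $\zeta\in(k^*)^m$ such that $\zeta^{\alpha'}$ has order $h$.
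Again by \eqref{e.lead}, $\sigma_\alpha(\zeta c)\equiv\sigma_\alpha(c)$.

Compare coefficients in these finitely many relations. We find $\theta<1$ such
that, for every $f$, each term of $\sigma_\alpha^*f$ whose exponent is not an
integer multiple of $\alpha$ has norm at most $\theta|f|$. Choose a chart with
$\lambda(T)>\theta$. There is then $P\in K[u]^3$ with $P(0)=0$ and
$\|\sigma_\alpha^*t-t-P(c^\alpha)\|\le\theta$. Let $u$ have radius
$\|c^\alpha\|$, and define $\omega(u)$ by $t\mapsto t+P(u)$. The substitution
$u=c^\alpha$ preserves norms. So by \eqref{e.taylor}, $\omega$ is a family with
$\omega(c^\alpha)\equiv\sigma_\alpha(c)$. It is bounded, it is not small, and
$\omega\preceq\sigma$. Now \eqref{e.lead} gives
$\omega(u)\omega(u')\equiv\omega(u+u')$.

Let $\omega_1,\dots,\omega_n$ represent the distinct classes of conjugates of
$\omega$ in the definition of boundedness; $H$ permutes these classes. Each
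$\omega_i$ is additive modulo $\equiv$. Since $\sigma$ is symmetric,
$\omega_i\preceq\sigma$, and \eqref{e.lead} gives
$\omega_i(u)\omega_j(u')\equiv\omega_j(u')\omega_i(u)$. Therefore
$\Sigma(c)=\omega_1(c_1)\cdots\omega_n(c_n)$ satisfies (1)--(3) for a suitable
$\theta<1$.
\end{proof}

\section{Equivariant local uniformization}\label{s.lu}

We can now finish the proof of Proposition~\ref{p.lu}. Let $\Sigma$ and $\theta$
be as in Proposition~\ref{p.add}, and let $r$ be the radius of the parameters.
All radii and bounds chosen below will lie in $|x|^{\bbQ}$, so that the
affinoids that occur are strict over $k((x))$. They are reduced, so their rings
of power-bounded functions are Noetherian \cite[\S6.4.1]{BGR}.

\begin{prop}\label{p.nbhd}
There are a number $r_2>r$ and a rational subdomain $W$ of some $D(O,\rho)$ which
contains $\nu$, is $H$-invariant, and satisfies $\Sigma(c)W\subset W$ for
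$|c|\le r_2$.
\end{prop}

\begin{proof}
Choose a chart $T$ and a number $\theta_1$ with $\theta<\theta_1<\lambda(T)$. Let
$O$ be an $H$-invariant local model dominating $T$. For points $b,b'$ of $D(O)$
with values in the same complete field, write $b\approx b'$ if
$|f(b)-f(b')|\le\theta_1$ for all $f\in\wh O$. This is an $H$-invariant
equivalence relation.

Let $U'=D(O,\rho)$ be a neighborhood of $\nu$. Choose a smaller $H$-invariant
affinoid neighborhood $U$, and $r_1>r$, such that $\Sigma(c)b$ and
$\Sigma(c)\Sigma(c')b$ are defined and lie in $U'$ for $b\in U$ and
$|c|,|c'|\le r_1$. After shrinking $U$ and $r_1$ we have, for all $\gamma\in H$,
\begin{equation}\label{e.rel}
\Sigma(c)\Sigma(c')b\approx\Sigma(c+c')b,\qquad
\gamma^{-1}\Sigma(c)\gamma b\approx\Sigma(\pi_\gamma c)b.
\end{equation}
To see this, consider the differences of the values of $f$ on the two sides, for
all $f\in\wh O$ and $\gamma\in H$. They are power-bounded functions of
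$(b,c,c')$, so finitely many of them generate the ideal generated by all. These
finitely many are bounded by $\theta$ for $b=\nu$ and $|c|,|c'|\le r$, and hence
by $\theta_1$ on a neighborhood of this compact set.

Next choose finitely many polynomials $f_j\in k[t]$ and numbers $\rho_j>|f_j|$
such that the inequalities $|f_j(b)|\le\rho_j$ define a subset of $U$ in $D(T)$.
Upper bounds suffice here, because $|t_1|$ is constant on $D(T)$ and an
inequality $|f^e-at_1^n|<|t_1|^n$, with $a\in k^*$, fixes the value of $|f|$. Put
\[ W_0=\{b\in D(T):\ |\partial^\alpha f_j(b)|\,\theta_1^{|\alpha|}\le\rho_j
\text{ for all } j,\alpha\},\qquad W_1=\bigcap_{\gamma\in H}\gamma W_0. \]
The set $W_0$ lies in $U$, it contains $\nu$ since $\theta_1<\lambda(T)$, and it
is a union of $\approx$-classes. The same holds for the $H$-invariant set $W_1$.
The inequalities defining $W_1$ can all be written as $|h|\le|x|^n$, with
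$h\in\wh O$ and a common $n$. As $\wh O$ is Noetherian, finitely many $h$ suffice.

For $r<r_2<r_1$, put
\[ W=\{b\in W_1:\ \Sigma(c)b\in W_1\text{ for all } |c|\le r_2\}, \]
where $c$ ranges over all complete extension fields. Write
$\Sigma^*h=\sum h_\alpha c^\alpha$. Then $W$ is cut out in $W_1$ by the
inequalities $|h_\alpha|\,r_2^{|\alpha|}\le|x|^n$, all but finitely many of which
hold automatically. So $W$ is a rational subdomain. At $\nu$ we have
$|h_\alpha|\,r^{|\alpha|}<|x|^n$ for $\alpha\ne0$, so $\nu\in W$ if $r_2$ is close
to $r$. Since $W_1$ is a union of $\approx$-classes, the two relations
\eqref{e.rel} show that $W$ is stable under $\Sigma(c)$ and under $H$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.lu}]
The domain $W$ is rational in the generic fiber of the $x$-adic completion of an
affine open subset of a model. Blow up the ideal generated by its defining
functions and normalize. This shows that the ring of power-bounded functions on
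$W$ is the $x$-adic completion of the ring of an affine open subset of a normal
model. Its completion at the reduction of $\nu$ is thus $\wh O_1$, for a normal
local model $O_1$. Since $H$ acts on $W$ and fixes $\nu$, the ring
$O_1=K\cap\wh O_1$ is $H$-invariant.

Choose $l>0$ prime to $p$ and $a\in\bbZ$ such that
\[ r<|x|^{a/l}\le|x|^{2/l}\,r_2. \]
Let $W'\to W$ be the cover $y^l=x$, and let $B$ be its ring of power-bounded
functions. Choose $\nu'\in W'$ over $\nu$, and let $A$ be the completion of $B$ at
the reduction of $\nu'$. It is the normalization of $\wh O_1$ in the field
extension generated by $y$. The Galois group $\mu$ of this extension has order
dividing $l$. Every $\gamma\in H$ lifts to $A$, because the unit $\gamma x/x$ is
an $l$th power in $\wh O_1$.

The function $\Sigma^*x/x$ has absolute value $1$ on $W\times B_{r_2}$ and equals
$1$ at $c=0$. So it differs from $1$ by a function of norm less than $1$. It
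therefore has an $l$th root, and $\Sigma$ lifts to $W'\times B_{r_2}\to W'$. For
$f\in B$ write $\Sigma^*f=\sum f_\alpha c^\alpha$. Then
$|f_\alpha|\,r_2^{|\alpha|}\le1$ on $W'$, so
$f_\alpha y^{a|\alpha|}\in y^{2|\alpha|}B$. For each vector $v$ over $k$, the
formula
\[ \varphi_v(f)=\sum\nolimits_\alpha f_\alpha\,y^{a|\alpha|}v^\alpha \]
thus defines an endomorphism of $B$ congruent to the identity modulo $y^2$. It
induces an element of $\Aut^\circ(A)$.

If all $\varphi_v$ fixed $\nu'$, we would have
$|f_\alpha|\,|x|^{a|\alpha|/l}\le|f|$ for all $f\in R$ and all $\alpha$. This
would give $d(\Sigma,\id)\le r/|x|^{a/l}<1$, whereas $\Sigma$ is not small. So
$\Aut^\circ(A)$ moves $\nu'$. By Lemma~\ref{l.fix} there is a normal model $Y$ of
$A$, given by an ideal invariant under all automorphisms of $A$, which is regular
at the center of $\nu'$.

The quotient $Y/\mu$ is a normal $H$-model of $\wh O_1$. Its completed local ring
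at the center of $\nu$ is therefore $\wh O_2$, for a normal $H$-invariant local
model $O_2$. As $p\nmid l$, the ring $\wh O_2$ is the ring of invariants of a
linear action of a subgroup of $\mu$ on $k[[s_1,s_2,s_3]]$. Scaling the $s_i$
gives an action of $\bbG_m$ on $\wh O_2$ with positive weights on the maximal
ideal. By Lemma~\ref{l.her} this action fixes $\nu$, and then
Lemma~\ref{l.torus} gives $|x|=0$. This contradiction shows that there is no
$\Gamma$-singular valuation.
\end{proof}

\section{Proof of Theorem~\ref{main}}

Normalization commutes with smooth morphisms, so we may assume that $X$ is normal.
Put $X^{(0)}=X$. Let $C_i$ be the reduced union of those components of the
singular locus of $X^{(i)}$ whose generic points lie over points of codimension
$2$ in $X$, and let $X^{(i+1)}$ be the normalized blowup of $C_i$. By (L), $C_i$
is eventually empty. The resulting scheme $L(X)$ is regular outside the fibers
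over finitely many closed points of codimension $3$. This construction is
intrinsic, makes sense for normal excellent schemes, and commutes with regular
morphisms.

Let $R$ and $\Gamma=\Aut_{k_0}(R)$ be as in Section~\ref{s.red}, and take
$X_0=L(\Spec R)$. This is a normal blowup of a $\Gamma$-invariant ideal, and it is
regular outside the closed fiber. By Propositions~\ref{p.lu} and~\ref{p.patch}
there is a $\Gamma$-invariant sheaf of ideals $\cI_R$ on $X_0$, cosupported in the
closed fiber, whose blowup is regular. Choose one such sheaf for each
$k_0$-isomorphism class of rings $R$, taking the unit ideal if $X_0$ is regular. By
$\Gamma$-invariance this defines $\cI_R$ for every $R$, compatibly with all
$k_0$-isomorphisms.

Let $\xi\in X$ be a point of codimension $3$, and let $R$ be the completed local
ring of $X_k$ at a point over $\xi$. The sheaf $\cI_R$ contains a power of $\fm$
and is invariant under $\Gal(k/k_0(\xi))$. So it descends to a sheaf of ideals
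$\cI_\xi$ on $L(X)$, cosupported over $\xi$. All but finitely many $\cI_\xi$ are
trivial. Define $F(X)$ to be the blowup of $L(X)$ in their product. It is regular,
hence smooth over $k_0$, and $F(X)\to X$ is projective and is an isomorphism over
the smooth locus.

Let $X'\to X$ be smooth, with $\dim X'\le3$. Then $L(X')=L(X)\times_XX'$. Let
$\xi'\in X'$ be a point of codimension $3$, with image $\xi$. If $\xi$ has
codimension $3$, the morphism is \'etale at $\xi'$ and identifies the two rings
$R$, so $\cI_{\xi'}$ is the pullback of $\cI_\xi$ over $\xi'$. Otherwise $L(X)$ is
regular over $\xi$, so $L(X')$ is regular over $\xi'$ and $\cI_{\xi'}$ is trivial.
Hence $F(X')=F(X)\times_XX'$. \qed

\begin{proof}[Proof of Corollary~\ref{cor}]
After base change to $k$, every ideal blown up in the construction of $F(X)$ is
invariant under all automorphisms of $X_k$. This gives (1) for abstract groups. It
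also gives (1) for smooth algebraic groups, since then $G(k)$ is schematically
dense in $G_k$, and normalization commutes with the base change $G\times X\to X$.
For (2), apply (1) to the closure of the graph. For a Deligne--Mumford stack,
carry out the construction on an \'etale atlas. Each normalization and each ideal
commutes with \'etale morphisms, so they descend to the stack.
\end{proof}

\begin{remark}
The functor $F$ depends on one choice for each isomorphism class of complete local
rings, and $F(X)\to X$ is not obtained as a sequence of blowups with smooth
centers. The proof of Proposition~\ref{p.lu} uses that the local rings contain an
algebraically closed coefficient field. We make no claim about imperfect ground
fields or about mixed characteristic.
\end{remark}

\begin{thebibliography}{BGR}

\bibitem[AW]{AW} D. Abramovich, J. Wang, \emph{Equivariant resolution of
singularities in characteristic $0$}, Math. Res. Lett. \textbf{4} (1997), 427--433.

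\bibitem[Be]{Be} V. G. Berkovich. Spectral theory and analytic geometry over
non-Archimedean fields. Amer. Math. Soc., 1990.

\bibitem[BM]{BM} E. Bierstone, P. D. Milman, \emph{Canonical desingularization in
characteristic zero by blowing up the maximum strata of a local invariant},
Invent. Math. \textbf{128} (1997), 207--302.

\bibitem[BGR]{BGR} S. Bosch, U. G\"untzer, R. Remmert. Non-Archimedean analysis.
Springer, 1984.

\bibitem[Bu]{Bu} F. Buonerba, \emph{Functorial resolution of tame quotient
singularities in positive characteristic}, arXiv:1511.00550.

\bibitem[CJS]{CJS} V. Cossart, U. Jannsen, S. Saito, \emph{Canonical embedded and
non-embedded resolution of singularities for excellent two-dimensional schemes},
arXiv:0905.2191, whose numbering we follow. Published as: Desingularization:
invariants and strategy, Lecture Notes in Math. \textbf{2270}, Springer, 2020.

\bibitem[CP1]{CP1} V. Cossart, O. Piltant, \emph{Resolution of singularities of
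threefolds in positive characteristic I}, J. Algebra \textbf{320} (2008),
1051--1082; \emph{II}, J. Algebra \textbf{321} (2009), 1836--1976.

\bibitem[CP2]{CP2} V. Cossart, O. Piltant, \emph{Resolution of singularities of
arithmetical threefolds}, J. Algebra \textbf{529} (2019), 268--535.

\bibitem[Hi]{Hi} H. Hironaka, \emph{Resolution of singularities of an algebraic
variety over a field of characteristic zero, I, II}, Ann. of Math. \textbf{79}
(1964), 109--326.

\bibitem[Hu]{Hu} Y. Hu, \emph{Introduction to universal equations and
characteristic-free resolution}, arXiv:2608.10272.

\bibitem[Ko]{Ko} J. Koll\'ar. Lectures on resolution of singularities. Princeton
University Press, 2007.

\bibitem[Li]{Li} J. Lipman, \emph{Desingularization of two-dimensional schemes},
Ann. of Math. \textbf{107} (1978), 151--207.

\bibitem[MN]{MN} G. Mart\'inez-N\'u\~nez, \emph{Equivariant resolution of
singularities for $T$-varieties in positive characteristic}, arXiv:2611.18258.

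\bibitem[NS]{NS} J. Novacoski, M. Spivakovsky, \emph{Reduction of local
uniformization to the rank one case}, arXiv:1204.4751.

\bibitem[RG]{RG} M. Raynaud, L. Gruson, \emph{Crit\`eres de platitude et de
projectivit\'e}, Invent. Math. \textbf{13} (1971), 1--89.

\bibitem[RY]{RY} Z. Reichstein, B. Youssin, \emph{Equivariant resolution of points
of indeterminacy}, Proc. Amer. Math. Soc. \textbf{130} (2002), 2183--2187.

\bibitem[Ti]{Ti} C. Tian, \emph{Resolution of singularities in positive
characteristic: Frobenius--Hasse towers and exceptional-history descent},
arXiv:2608.20066.

\bibitem[Za]{Za} O. Zariski, \emph{Reduction of the singularities of algebraic
three dimensional varieties}, Ann. of Math. \textbf{45} (1944), 472--542.

\end{thebibliography}
\end{document}
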